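# Scaling limit of rapidly mixing drainage networks in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random planar forests in which each vertex has one outgoing edge, pointing upwards, and edges do not cross. Suppose that such a network is translation invariant, that it mixes faster than any power of the distance, and that the number of edges meeting a unit square has finite moments. We prove that it is then a single tree, that it converges to the Brownian web under diffusive scaling, and that its basins obey the scaling laws of Scheidegger's model. No renewal structure, finite energy, symmetry or non-degeneracy is assumed. For networks invariant only under $\mathbb Z^2$ there is exactly one other possibility, a pinned phase with an integer density of bi-infinite paths. As applications we obtain the Brownian web limit of the directed spanning forest on the Ginibre ensemble, on the zeros of the Gaussian entire function and on Gaussian perturbed lattices.

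## 1 Introduction and main results

River basins and routing schemes are both modelled by random directed forests, in which a local rule joins each source to one source further downstream. The simplest example is Scheidegger's model [S67], whose paths are coalescing random walks. Its scaling limit is the Brownian web [A79, FINR04], and its basins obey power laws of the kind seen in real rivers [RR97]. One expects the choice of rule and of sources to be irrelevant at large scales. Schertzer, Sun and Swart [SSS17, Section 7.2.5] conjectured convergence to the Brownian web for several models, on the ground that their dependence is local.

This has been confirmed one model at a time: for Poisson trees [FFW05], Howard's model [CFD09], a discrete directed forest [RSS16A], and the directed spanning forest (DSF) of [BB07] on a Poisson process [CSST21, G25]. In all these models the sources are placed independently. Motivated by hyperuniform point processes, Ghosh and Saha [GS20] treated the DSF on a lattice with bounded uniform perturbations. Roy, Saha and Sarkar [RSS23], whose paper is our starting point, treated Howard's rule with unbounded discrete perturbations that never move a point downwards.

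All these proofs use a Markov or renewal structure. We know of no such structure for the two standard hyperuniform processes, the Ginibre ensemble and the zeros of the Gaussian entire function. Both are rigid: the points outside a disc determine the number of points inside it [GP17].

Two kinds of general results are available. Chaika and Krishnan [CK19] on the lattice, and Garcia-Sanchez [G26] in the plane, showed that an ergodic planar drainage network is either one tree with one end or infinitely many trees with two ends. The paper [G26] asks for general assumptions that decide between these cases. For compositions of *independent* monotone maps, under a non-degeneracy assumption, Norris and Turner [NT15] proved convergence to coalescing Brownian motions. Chen, Li, Procaccia and Zong [CLPZ26] recently gave further conditions under which such flows converge to the Brownian web.

We show that decay of dependence by itself forces both coalescence and the Brownian web limit.

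Let us define the model. Write $\mathbf u=(\mathbf u(1),\mathbf u(2))$, call the second coordinate height or time, and let $|\cdot|$ be the supremum norm. A *drainage network* $G$ consists of a non-empty set $V\subset\mathbb R^2$ and a map $h:V\to V$ with $h(\mathbf u)(2)>\mathbf u(2)$. Its edges are the segments $[\mathbf u,h(\mathbf u)]$. We require that bounded sets meet finitely many edges, and that two edges meet only at a common endpoint.

Let $|G|$ be the union of the edges, and let $S_t=\{x:(x,t)\in|G|\}$. For $(x,s)\in\mathbb R^2$, let $\pi^{x,s}$ be the path that starts at time $s$ from the first point of $S_s\cap[x,\infty)$ and follows the edges upwards. Then $\pi^{x,s}(t)$ is non-decreasing in $x$.

The *basin* of $x\in S_0$ is $\{(y,s):s\le0,\ \pi^{y,s}(0)=x\}$. Let $\rho(t)$ be the expected number of points of $S_0\cap[0,1)$ whose basin reaches height $-t$. Let $\nu(a)$ be the expected number whose basin has area greater than $a$. Finally, let $\bar{\mathcal X}_n(v,\sigma)$ be the closure of the set of paths from all vertices after the change of coordinates
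$$(x,t)\mapsto\Big(\frac{x-vt}{\sigma\sqrt n},\ \frac tn\Big).\tag{1.1}$$

**Definition 1.1.** A random network belongs to the *Scheidegger class* if almost surely all the paths $\pi^{x,s}$ are defined on $[s,\infty)$, and there are $v\in\mathbb R$ and $\sigma,c,C>0$ such that:

(a) almost surely $G$ is connected and has no bi-infinite path;

(b) $\bar{\mathcal X}_n(v,\sigma)$ converges in distribution to the Brownian web;

(c) for all $x,y\in\mathbb R$ and $t>0$,
$$\mathbb P\big(\pi^{x,0}(t)\ne\pi^{y,0}(t)\big)\le \frac{C(1+|x-y|)}{\sqrt t};$$

(d) $\rho(t)\sim 1/(\sigma\sqrt{\pi t})$ as $t\to\infty$, and $ca^{-1/3}\le\nu(a)\le Ca^{-1/3}$ for $a\ge1$.

We write $\operatorname{neg}(r)$ for a finite non-increasing function on $[0,\infty)$ that decays faster than every power of $r$. It may change from line to line.

**Definition 1.2.** A family of $\sigma$-fields $(\mathcal G_{\mathbf z})_{\mathbf z\in\mathbb Z^2}$ is *rapidly mixing* if
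$$|\mathbb P(E\cap F)-\mathbb P(E)\mathbb P(F)|\le\sum_{\mathbf a\in A}\sum_{\mathbf b\in B}\operatorname{neg}(|\mathbf a-\mathbf b|)\tag{1.2}$$
for all finite $A,B\subset\mathbb Z^2$ and all $E\in\bigvee_{A}\mathcal G_{\mathbf a}$, $F\in\bigvee_{B}\mathcal G_{\mathbf b}$. A random closed set is rapidly mixing if its intersections with the squares $\mathbf z+[0,1]^2$ generate such a family.

By approximation, (1.2) extends to infinite $A$ and $B$. It bounds covariances only, and gives no uniform control of conditional probabilities.

**Theorem 1.3.** *Let $G$ be a random drainage network whose law is invariant under the translations of $\mathbb R^2$. Suppose that $|G|$ is rapidly mixing, and that the number of edges meeting $[0,1]^2$ has moments of all orders. Then $G$ belongs to the Scheidegger class.*

Fix any norm $\|\cdot\|$ on $\mathbb R^2$. In the DSF on a point set $V$, the vertex $h(\mathbf u)$ is the nearest point of $V$ strictly higher than $\mathbf u$.

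**Theorem 1.4.** *The DSF belongs to the Scheidegger class when $V$ is any of the following:*

*(i) a non-empty, translation invariant, rapidly mixing point process whose correlation function of each order is bounded, for example the Ginibre ensemble;*

*(ii) the zero set of the Gaussian entire function $\sum_k\zeta_kz^k/\sqrt{k!}$;*

*(iii) $\{\mathbf z+\Lambda_{\mathbf z}:\mathbf z\in\mathbb Z^2\}$, where the $\Lambda_{\mathbf z}$ are i.i.d. with a density satisfying $0<p(\mathbf x)\le\operatorname{neg}(|\mathbf x|)$, for example Gaussian with any positive variance.*

Both theorems come from a dichotomy for lattice invariant networks, in which only combinatorial information is required to mix. For $\mathbf z=(j,n)\in\mathbb Z^2$, the *cell* $\mathbf z$ is $[j,j+1)\times\{n\}$. It contains $N_{\mathbf z}=\#(S_n\cap[j,j+1))$ points of $|G|$, which we rank from left to right. The *code* $\omega_{\mathbf z}$ lists, for each of these points in order, the cell (relative to $\mathbf z$) and the rank of the point reached by its path at time $n+1$. Put
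$$R_{\mathbf z}=N_{\mathbf z}+\sup\{|\pi^{y,n}(t)-j|:\ y\in[j,j+1),\ t\in[n,n+1]\}.$$
Our assumptions are:

- **(A1)** the law of $G$ is invariant under $\mathbb Z^2$;
- **(A2)** almost surely all the paths $\pi^{x,s}$ are defined on $[s,\infty)$, and $R_{\mathbf 0}$ has moments of all orders;
- **(A3)** the family $(\sigma(\omega_{\mathbf z}))_{\mathbf z\in\mathbb Z^2}$ is rapidly mixing.

**Theorem 1.5.** *Under (A1)–(A3), exactly one of the following holds.*

*(I) $G$ belongs to the Scheidegger class.*

*(II) $G$ is pinned: $\sup_n\mathbb E(\pi^{0,0}(n)-vn)^2<\infty$ for some $v$, there are almost surely infinitely many disjoint bi-infinite paths, and $\rho(t)$ decreases to a positive integer.*

*In particular, (I) holds if $\rho(t)<1$ for some $t\ge0$.*

**Remark 1.6.** The vertical edges of $\mathbb Z^2$ give an example of (II). If the law of $G$ is symmetric under $(x,t)\mapsto(-x,t)$, then $v=0$. Theorem 1.5 covers the network of [RSS23]; see Remark 8.3. For Howard's model with independent sources, finer results on basins than (d) were obtained in [RSS16B].

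Some rate of mixing is necessary. After a linear change of coordinates, the tree of diagonal geodesics in exponential last passage percolation satisfies (A1) and (A2) and is a factor of an i.i.d. field. Yet its paths at distance $r$ merge after a time of order $r^{3/2}$ [BSS19]. We have not looked for the optimal rate, and our method is confined to the plane.

The proof has three main steps.

1. We enclose a path between two paths started slightly later, which are almost independent of the past. This shows that displacements are approximately additive, with an error bounded by a small power of their own standard deviation. Hence the fluctuations are either diffusive or bounded.
2. In the diffusive case, a recursion for $\rho$ turns approximate coalescence into exact coalescence and yields the sharp constant in (d).
3. In the bounded case, the current of bi-infinite paths is a coboundary, which forces their density to be an integer. A dilation then excludes this case for networks invariant under $\mathbb R^2$.

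Some of the ingredients come from earlier work. Parabolic regions are used in [RSS23]. Monotonicity was used to overcome non-uniform mixing in the law of large numbers of Blondel, Hilário and Teixeira [BHT20]. The third step adapts the argument by which Aizenman, Goldstein and Lebowitz [AGL01] derive symmetry breaking from bounded charge fluctuations.

### 1.1 The Brownian web

We use the framework of [FINR04]. Let $\Pi$ be the space of continuous paths, each with a starting time, in the compactified plane. Convergence in $\Pi$ means locally uniform convergence together with convergence of starting times. Let $\mathcal H$ be the space of compact subsets of $\Pi$ with the Hausdorff metric. The Brownian web is the random element of $\mathcal H$ obtained as the closure of coalescing Brownian motions started from a countable dense set.

We use the density criterion of Newman, Ravishankar and Sun, in its form for non-crossing paths.

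**Theorem 1.7** ([NRS05, Theorem 1.4]; see also [SS11] and [SSS17, Section 6]). *Let $\Xi_n$ be random elements of $\mathcal H$ consisting of non-crossing paths. They converge in distribution to the Brownian web if the following two conditions hold.*

*$(I_1)$ There are paths $\pi_n^{\mathbf y}\in\Xi_n$, for $\mathbf y\in\mathbb R^2$, such that any finitely many of them converge jointly to coalescing Brownian motions started from the corresponding points.*

*$(E)$ For all $t_0$, $t>0$ and $a<b$, let $\hat\eta_n$ be the number of points of $(a,b)$ occupied at time $t_0+t$ by paths of $\Xi_n$ started no later than $t_0$. Then $\limsup_n\mathbb E\hat\eta_n\le(b-a)/\sqrt{\pi t}$.*

In the references, $(E)$ is imposed on subsequential limits. That form follows from ours by lower semicontinuity and Fatou's lemma. Tightness follows from $(I_1)$ by [FINR04, Proposition B.2].

## 2 Parabolic regions and loss of memory

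In Sections 2–7 we assume (A1)–(A3). Let $\mathcal F_s=\sigma(\omega_{\mathbf z}:\mathbf z(2)\le s)$.

For $(x,s)\in\mathbb Z^2$, the *itinerary* of $\pi^{x,s}$ is the sequence of its cells and ranks at times $s,s+1,\dots$. It can be read from the code: inspect $(x,s),(x+1,s),\dots$ until a non-empty cell is found, and then follow the lists. Up to time $n$ it is $\mathcal F_n$-measurable. Two itineraries also determine whether the two paths have coalesced by a given integer time.

For an integer $g\ge1$ put $\hat g=4g^2$, and define
$$\nabla_g(x,s)=\{(x',s+k)\in\mathbb Z^2:\ k\ge0,\ |x'-x|\le(g+k)^2\},$$
$$E_g(x,s)=\{R_{(x',s+k)}\le g+k\ \text{ for all }(x',s+k)\in\nabla_g(x,s)\}.$$

**Lemma 2.1.** *We have $\mathbb P(E_g(x,s)^c)\le\operatorname{neg}(g)$. On $E_g(x,s)$, for all $y\in[x,x+1)$ and all integers $k\ge0$,*
$$|\pi^{y,s}(t)-x|\le(g+k)^2\quad\text{for }t\in[s,s+k],\tag{2.1}$$
$$\pi^{x-\hat g,\,s+g}(t)\le\pi^{y,s}(t)\le\pi^{x+\hat g,\,s+g}(t)\quad\text{for }t\ge s+g.\tag{2.2}$$

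*Proof.* The probability is at most $\sum_{k\ge0}(2(g+k)^2+1)\mathbb P(R_{\mathbf 0}>g+k)$, which is $\operatorname{neg}(g)$ by (A2). For $k\le1$, (2.1) follows from $R_{(x,s)}\le g$. Suppose it holds for some $k\ge1$. At time $s+k$ the path is then in a cell of $\nabla_g(x,s)$. During the next unit of time it therefore stays within $(g+k)^2+g+k\le(g+k+1)^2$ of $x$. This proves (2.1). Taking $k=g$ and using monotonicity gives (2.2). ∎

**Lemma 2.2.** *Let $Y\in[-1,1]$ be a function of the itineraries of at most two paths started from deterministic lattice points of height $s+g$. Then*
$$\mathbb E\big|\mathbb E(Y\mid\mathcal F_s)-\mathbb EY\big|\le\operatorname{neg}(g),$$
*uniformly in $Y$ and in the starting points.*

*Proof.* Let $P$ be the union of the regions $\nabla_g$ at the starting points. Put $Y'=Y$ if reading the itineraries involves only cells of $P$, and $Y'=0$ otherwise. Then $Y'$ is a function of the code in $P$, and $\mathbb P(Y'\ne Y)\le\operatorname{neg}(g)$ by Lemma 2.1.

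For the half-plane $\{\mathbf z(2)\le s\}$ and the set $P$, the right side of (1.2) is at most
$$\alpha=2\sum_{k\ge0}(2(g+k)^2+1)\operatorname{neg}(g+k)=\operatorname{neg}(g).$$
So every event $F$ determined by the code in $P$ satisfies
$$\mathbb E|\mathbb P(F\mid\mathcal F_s)-\mathbb P(F)|=2\sup_{E\in\mathcal F_s}\big(\mathbb P(E\cap F)-\mathbb P(E)\mathbb P(F)\big)\le2\alpha.$$
Apply this to $F=\{Y'>u\}$ and integrate over $u\in[-1,1]$. ∎

Let $D_n=\lfloor\pi^{0,0}(n)\rfloor$. Applying (2.1) for every $g$ gives
$$\|D_n\|_p\le C_pn^2\qquad(n\ge1,\ p<\infty).\tag{2.3}$$
The next lemma replaces the Markov property.

**Lemma 2.3.** *Let $\pi$ start from a lattice point of height at most $s\in\mathbb Z$. Let $A\in\mathcal F_s$ be an event on which $\lfloor\pi(s)\rfloor=x$. For all integers $m,g\ge1$ and $y$,*
$$\mathbb P(A)\mathbb P(D_m>y+2\hat g)-\operatorname{neg}(g)\le\mathbb P\big(A,\ \lfloor\pi(s+m)\rfloor-x>y\big)\le\mathbb P(A)\mathbb P(D_m>y-2\hat g)+\operatorname{neg}(g).$$

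*Proof.* Suppose that $m\ge g$, and let $F=\{\lfloor\pi^{x+\hat g,s+g}(s+m)\rfloor-x>y\}$. By (2.2) and Lemma 2.2, the middle term is at most
$$\mathbb P(A\cap F)+\operatorname{neg}(g)\le\mathbb P(A)\mathbb P(F)+\operatorname{neg}(g).$$
On $E_g(x+2\hat g,s)$ we have $\pi^{x+\hat g,s+g}\le\pi^{x+2\hat g,s}$. By (A1), it follows that $\mathbb P(F)\le\mathbb P(D_m>y-2\hat g)+\operatorname{neg}(g)$. The lower bound is proved in the same way, with $x-\hat g$ and $x-2\hat g$.

Now suppose that $m<g$. Outside an event of probability $\operatorname{neg}(g)$, (2.1) gives $|D_m|\le\hat g$, and also $|\lfloor\pi(s+m)\rfloor-x|\le\hat g$ on $A$. Both bounds follow. ∎

## 3 Properties of a single path

Let $\mu_n$ and $b_n$ be the mean and standard deviation of $D_n$. Write $W_p(U,U')$ for the $L^p$ Wasserstein distance between the laws of $U$ and $U'$. Let $D'_m$ be a copy of $D_m$ independent of $D_n$.

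**Proposition 3.1.** *For every $p\ge1$ and $\epsilon>0$ there is $C$ such that, for all $n,m\ge1$,*
$$W_p(D_{n+m},\,D_n+D'_m)+W_p(D_{n+m}-D_n,\,D_m)\le C(1+b_n+b_m)^\epsilon.$$

*Proof.* Let $(U,U')$ be either of the two pairs, and put $\Sigma=1+b_n+b_m$. Fix $K\ge1$. Apply Lemma 2.3 with $s=n$ and $A=\{D_n=x\}$, and sum over the at most $3\Sigma g^K$ integers $x$ with $|x-\mu_n|\le\Sigma g^K$. By Chebyshev's inequality, the other values of $x$ have total probability at most $g^{-2K}$. The total error is thus at most $g^{-2K}+3\Sigma g^K\operatorname{neg}(g)$. Since $K$ is arbitrary, for all integers $y$ and $g\ge1$ we get
$$\mathbb P(U'>y+2\hat g)-\Sigma\operatorname{neg}(g)\le\mathbb P(U>y)\le\mathbb P(U'>y-2\hat g)+\Sigma\operatorname{neg}(g).\tag{3.1}$$

Couple $U$ and $U'$ as non-decreasing functions of one uniform variable. This coupling does not depend on $g$. For every integer $u$, (3.1) gives
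$$\mathbb P(U'=u,\ U>u+2\hat g)\le\big(\mathbb P(U>u+2\hat g)-\mathbb P(U'>u)\big)_+\le\Sigma\operatorname{neg}(g).$$
Likewise $\mathbb P(U'=u,\ U<u-2\hat g)\le\Sigma\operatorname{neg}(g)$.

The standard deviation of $U'$ is at most $\Sigma$. Summing over $|u-\mathbb EU'|\le\Sigma g^K$ as before, we obtain
$$\mathbb P(|U-U'|>8g^2)\le\Sigma^2\operatorname{neg}(g)\qquad\text{for all }g\ge1.$$
Hence $\mathbb P(|U-U'|>x)\le C_K\Sigma^2x^{-K}$ for every $K$ and all $x>0$. For $K>p$ this gives $\|U-U'\|_p\le C\Sigma^{2/K}$. ∎

**Proposition 3.2.** *There are $v\in\mathbb R$ and $\sigma\ge0$ such that:*

*(i) $\|D_n-vn\|_4\le C\sqrt n$, and $(D_n-vn)/\sqrt n$ converges in distribution to $N(0,\sigma^2)$;*

*(ii) if $\sigma=0$, then $\sup_n\|D_n-vn\|_2<\infty$.*

*Proof.* The mean and the standard deviation are Lipschitz functions for $W_2$. So Proposition 3.1 gives
$$|\mu_{n+m}-\mu_n-\mu_m|+\big|b_{n+m}-(b_n^2+b_m^2)^{1/2}\big|\le C_\epsilon(1+b_n+b_m)^\epsilon.\tag{3.2}$$
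With $\epsilon=1/16$, the right side is at most $C(n+m)^{1/8}$ by (2.3). Take $m=n$ and sum geometric series. This shows that the limits
$$\mu^*(n)=\lim_k2^{-k}\mu_{2^kn},\qquad b^*(n)=\lim_k2^{-k/2}b_{2^kn}$$
exist and differ from $\mu_n$ and $b_n$ by $O(n^{1/8})$. By (3.2) at $(2^kn,2^km)$, the functions $\mu^*$ and $(b^*)^2$ are additive. Therefore, for some $v$ and $\sigma\ge0$,
$$\mu_n=vn+O(n^{1/8}),\qquad b_n=\sigma\sqrt n+O(n^{1/8}).\tag{3.3}$$

(i) Let $c_n=\|D_n-\mu_n\|_4$. Proposition 3.1 with $p=4$ gives
$$c_{n+m}\le(c_n^4+c_m^4+6b_n^2b_m^2)^{1/4}+C(n+m)^{1/8}.$$
So $c_k^*=\max_{n\le2^k}c_n$ satisfies $c^*_{k+1}\le2^{1/4}c^*_k+C2^{k/2}$. It follows that $c_n\le C\sqrt n$.

Now split $n$ into $k=\lceil n^{1/4}\rceil$ integers $n_i$ that differ by at most one. By repeated use of Proposition 3.1, $D_n$ is within $W_2$ distance $Ckn^{1/8}=o(\sqrt n)$ of a sum of independent copies of the $D_{n_i}$. This sum has mean $vn+o(\sqrt n)$ and variance $\sigma^2n+o(n)$. The centred fourth moments of its terms add up to $O(n^2/k)$. Lyapunov's theorem proves (i).

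(ii) By (3.2) with $\epsilon=1/2$, we have $b_{2n}\ge\sqrt2\,b_n-C(1+2b_n)^{1/2}$. So there is $b_*>0$ such that $b_n\ge b_*$ implies $b_{2n}\ge2^{1/4}b_n$. If some $b_n$ were at least $b_*$, then $b_{2^kn}\ge2^{k/4}b_*$ for all $k$. This contradicts (3.3) when $\sigma=0$.

Hence $(b_n)$ is bounded, and so is the right side of (3.2). Summing the geometric series again gives $\mu_n=vn+O(1)$. ∎

## 4 Properties of the joint process

**Proposition 4.1.** *Suppose that $\sigma>0$. Let $\mathbf z_1^n,\dots,\mathbf z_k^n\in\mathbb Z^2$ have images under (1.1) that converge to $\mathbf y_1,\dots,\mathbf y_k$. Then the scaled paths from these points converge jointly to coalescing Brownian motions started from $\mathbf y_1,\dots,\mathbf y_k$.*

*Proof.* We work on a bounded interval of scaled time and take $g=\lceil n^{1/8}\rceil$, so that $\hat g=O(n^{1/4})$. With probability tending to one, $E_g(x,s)$ holds for all $|x|,|s|\le n^3$. On this event the paths stay in $[-n^3,n^3]$, and each moves by at most $2\hat g$ during any interval $[s,s+g]$ with $s\in\mathbb Z$. Errors of size $\operatorname{neg}(g)$ may be summed over polynomially many positions.

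*Step 1: tightness.* Let $0\le a<b=O(n)$ be multiples of $g$. Proposition 3.1 with $\epsilon=1/32$, together with Proposition 3.2, gives
$$\|D_b-D_a-v(b-a)\|_4\le C\sqrt{b-a}+Cn^{1/16}\le C'\sqrt{b-a}.$$
By Kolmogorov's criterion, the scaled linear interpolation of $\pi^{0,0}$ along $g\mathbb Z$ is tight. With probability tending to one it is within $o(1)$ of the scaled path. By (A1) the same holds for each of our paths.

Let $(W^1,\dots,W^k)$ be a subsequential limit, with each path held constant before its starting time. Let $(\mathcal K_s)$ be the joint filtration.

*Step 2: each $W^i$ is a $(\mathcal K_s)$-Brownian motion.* Fix $s<t$, both later than the starting time of $W^i$. For $A\in\mathcal F_{\lfloor ns\rfloor}$, split $A$ according to the cell of the $i$-th path at time $\lfloor ns\rfloor$, and apply Lemma 2.3 to each part. By Proposition 3.2(i), the probability that $A$ occurs and that the scaled increment over $[s,t]$ exceeds $y$ is
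$$\mathbb P(A)\,\mathbb P(N(0,t-s)>y)+o(1),$$
uniformly in $A$. Up to a vanishing error, all the scaled paths before time $s$ are $\mathcal F_{\lfloor ns\rfloor}$-measurable. Hence $W^i_t-W^i_s$ has law $N(0,t-s)$ and is independent of $\mathcal K_s$.

*Step 3: separated paths are uncorrelated.* Fix $i\ne j$, a time $s$ later than both starting times, and $\eta,\delta\in(0,1)$. Put $m=\lfloor ns\rfloor$ and $m'=\lfloor n(s+\delta)\rfloor$. With $\chi(u)=(u\wedge1)\vee(-1)$, define
$$Y_x=\chi\Big(\frac{\lfloor\pi^{x,m+g}(m')\rfloor-x-vn\delta}{\sigma\sqrt n}\Big),\qquad x\in\mathbb Z.$$
The mean of $Y_x$ does not depend on $x$ and tends to $0$.

Consider the tube between heights $m+g$ and $m'$, of half-width $\eta\sigma\sqrt n/3$, around the line through $(x,m+g)$ with velocity $v$. By Steps 1 and 2, the itinerary of $\pi^{x,m+g}$ up to time $m'$ is read inside this tube, except with probability $Ce^{-c\eta^2/\delta}+o(1)$. If $|x-x'|\ge\eta\sigma\sqrt n$, the tubes of $x$ and $x'$ contain polynomially many cells and are at distance at least $c\eta\sqrt n$. So (A3) gives, uniformly in such $x$ and $x'$,
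$$|\mathbb EY_xY_{x'}|\le Ce^{-c\eta^2/\delta}+o(1).$$
Let $X$ and $X'$ be the integer parts of the $i$-th and $j$-th paths at time $m$. Summing Lemma 2.2 over their values, we obtain
$$\mathbb E\Big[\big|\mathbb E(Y_XY_{X'}\mid\mathcal F_m)\big|\,;\ |X-X'|\ge\eta\sigma\sqrt n\Big]\le Ce^{-c\eta^2/\delta}+o(1).\tag{4.1}$$

Next we compare $Y_X$ with the true increment. By (2.2), both the $i$-th path and $\pi^{X,m+g}$ lie between the two paths $\pi^{X\pm\hat g,m+g}$. For deterministic $x$, the variable
$$\lfloor\pi^{x+\hat g,m+g}(m')\rfloor-\lfloor\pi^{x-\hat g,m+g}(m')\rfloor$$
is non-negative, and by (A1) its mean is exactly $2\hat g$. It therefore exceeds $n^{1/3}$ with probability $o(1)$. By Lemma 2.2 this remains true at $x=X$. The same applies to $X'$.

We may thus pass to the limit in (4.1), testing against bounded continuous functions of the past. Write $\Delta W=W_{s+\delta}-W_s$. Removing the truncation $\chi$ from Gaussian increments costs $O(e^{-c/\delta})$. Therefore, as $\delta\to0$,
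$$\mathbb E\Big[\big|\mathbb E(\Delta W^i\Delta W^j\mid\mathcal K_s)\big|\,;\ |W_s^i-W_s^j|>2\eta\Big]=o(\delta).$$
We can write $d\langle W^i,W^j\rangle_u=\kappa_u\,du$ with $\kappa$ adapted and $|\kappa|\le1$. For almost every $s$, $\delta^{-1}\int_s^{s+\delta}\kappa_u\,du$ converges to $\kappa_s$ in $L^1$. Since $\eta$ is arbitrary, $\kappa_s=0$ on $\{W^i_s\ne W^j_s\}$ for almost every $s$.

*Step 4: identification.* The limiting paths do not cross, so the continuous martingale $W^i-W^j$ never takes both signs. It is a time-changed Brownian motion, and hence it stays at $0$ after reaching $0$.

Now stop each $W^j$ when it first meets a path of lower index, and continue it by an independent Brownian motion. By Step 3 and Lévy's theorem, the resulting processes are independent Brownian motions. The family $(W^j)$ is obtained from them by the usual coalescing rule. ∎

## 5 Tail distribution for the coalescence time and the size of basins

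Put
$$\xi^s_t=\{\pi^{x,s}(t):x\in\mathbb R\},\qquad q(r,n)=\mathbb P\big(\pi^{0,0}(n)\ne\pi^{r,0}(n)\big)\quad(r\in\mathbb N).$$
If a random set $\xi\subset\mathbb R$ is invariant in law under $r\mathbb Z$, its *density* is $r^{-1}\mathbb E\#(\xi\cap[0,r))$. Thus $\rho(n)$ is the density of $\xi^{-n}_0$. It is positive, finite and non-increasing. Let $\rho_\infty$ be its limit.

We use the mass transport principle in the following form. The image of a set of finite density under an equivariant random map has at most the same density. Equality holds exactly when the map is almost surely injective.

**Lemma 5.1.** *(i) The set $\{\pi^{x,0}(n):x\in r\mathbb Z\}$ has density $q(r,n)/r$. In particular,*
$$q(r,n)\le r\rho(n).\tag{5.1}$$

*(ii) Every bi-infinite path crosses height $0$, and the set of these crossings has density $\rho_\infty$. Almost surely, distinct bi-infinite paths never meet.*

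*Proof.* By (A2) and the Borel–Cantelli lemma, $R_{(j,n)}=o(|j|)$ for each $n$. Hence $\pi^{x,s}(t)\to\pm\infty$ as $x\to\pm\infty$, locally uniformly in $t$.

(i) Each point of the set has a last preimage in $r\mathbb Z$. These last preimages are exactly the $x\in r\mathbb Z$ with $\pi^{x,0}(n)\ne\pi^{x+r,0}(n)$. Mass transport gives the claim.

(ii) Suppose that the backward half of a bi-infinite path stayed above an integer height $s$. For large $x$ it would be confined between $\pi^{-x,s}$ and $\pi^{x,s}$, contradicting local finiteness. So bi-infinite paths cross every height.

Each point of $S_{n+1}$ has finitely many preimages in $S_n$. By König's lemma, the crossings of bi-infinite paths at height $n$ form the set $\bigcap_s\xi_n^s$, which has density $\rho_\infty$. Following paths maps the set at height $n$ onto the set at height $n+1$. The densities agree, so this map is injective. ∎

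For the rest of this section assume that $\sigma>0$. Let $\Phi(a)=\mathbb P(|N(0,2a)|<1)$. This is the probability that two independent Brownian motions started at distance $1$ have not met by time $a$. We have $\Phi(a)\sim1/\sqrt{\pi a}$ as $a\to\infty$.

Proposition 4.1 says only that paths come close. The next two inequalities will show that they merge.

**Lemma 5.2.** *Let $r\ge16$ and $g=\lfloor r^{1/4}\rfloor$. Uniformly in $m,n\ge1$,*
$$\rho(m+g+n)\le\frac{q(r,n)}r+\rho(m)\,q(2r,n)+\operatorname{neg}(r).\tag{5.2}$$
*Moreover, fix $a,\eta>0$ and let $t=\lfloor ar^2/\sigma^2\rfloor$. As $r\to\infty$, uniformly in $n\ge1$,*
$$q(r,\,t+g+n)\le\Phi(a)+2\eta r\rho(n)+o(1).\tag{5.3}$$

*Proof.* Note that $\hat g\le4\sqrt r\le r$. Call the cell $(x,0)$ *good* if $E_g(x,0)$ holds and $\pi^{x-r,g}(g+n)=\pi^{x+r,g}(g+n)$. By (2.2), a path through a good cell coincides at time $g+n$ with a path from $r\mathbb Z\times\{g\}$. So the images at time $g+n$ of the points of $\xi_0^{-m}$ in good cells have density at most $q(r,n)/r$.

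The variable $N=\#(\xi_0^{-m}\cap[0,1))$ is $\mathcal F_0$-measurable and at most $R_{\mathbf 0}$. By Lemmas 2.1 and 2.2 and the Cauchy–Schwarz inequality, the other points of $\xi_0^{-m}$ have density
$$\mathbb E[N;\ (0,0)\text{ is not good}]\le\rho(m)q(2r,n)+\operatorname{neg}(g).$$
Their images have no greater density. This proves (5.2).

For (5.3), let $X\le X'$ be the integer parts of $\pi^{0,0}(t)$ and $\pi^{r,0}(t)$. By Proposition 4.1, $\mathbb P(X'-X>\eta r)\le\Phi(a)+o(1)$. With probability tending to one, $|X|,|X'|\le r^5$ and $E_g(x,t)$ holds for all $|x|\le r^5$. If in addition $X'-X\le\eta r$, then after time $t+g$ both paths lie between
$$\pi^{X-\hat g,\,t+g}\quad\text{and}\quad\pi^{X+\lfloor\eta r\rfloor+\hat g,\,t+g}.$$
Sum Lemma 2.2 over the values of $X$. It shows that these two paths are distinct at time $t+g+n$ with probability at most $q(\lfloor\eta r\rfloor+2\hat g,n)+o(1)$. Now apply (5.1). ∎

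**Theorem 5.3.** *If $\sigma>0$, then properties (a), (c) and (d) of Definition 1.1 hold.*

*Proof. Step 1: $\rho_\infty=0$.* Suppose that $\rho_\infty>0$. Fix $\eta>0$ and let $t=\lfloor r^2/\sigma^2\rfloor$. By (A3), the code is ergodic under the horizontal shift. So the following two statements hold with probability tending to one as $r\to\infty$:

- at least $\rho_\infty r/2$ bi-infinite paths cross $[0,r)\times\{0\}$;
- every subinterval of $[vt-r,vt+r]$ of length at most $\eta r$ contains at most $3\rho(0)\eta r$ points of $S_t$.

By Proposition 4.1, with probability bounded away from zero, $\pi^{0,0}(t)$ and $\pi^{r,0}(t)$ both lie in $(vt-r,vt+r)$ and are less than $\eta r$ apart. The bi-infinite paths between them remain distinct by Lemma 5.1. Hence $\rho_\infty/2\le3\rho(0)\eta$, which is false for small $\eta$.

*Step 2: $u(n)=\sqrt n\,\rho(n)$ is bounded.* Let $r=\lceil8/\rho(n)\rceil$. By Step 1, $r\to\infty$ as $n\to\infty$, and $r\rho(n)\le9$ for large $n$. Apply (5.3) with $2r$ in place of $r$, with $a$ large and $\eta$ small. It gives an integer $C_0$ such that
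$$q(2r,\,C_0r^2+n)\le1/8\qquad\text{for all large }n.$$
If $u(n)\ge A:=9\sqrt{C_0}$, then $C_0r^2\le n$, and so $q(2r,2n)\le1/8$. In that case (5.2) yields, for large $n$,
$$\rho(4n)\le\frac1r+\frac{\rho(n)}8+\operatorname{neg}(r)\le\frac{\rho(n)}2,$$
that is, $u(4n)\le u(n)$. If instead $u(n)<A$, then $u(4n)\le2A$ by monotonicity of $\rho$. So $u$ is bounded along the powers of $4$, and by monotonicity it is bounded.

Property (c) now follows from (5.1). In particular, any two paths from the same integer height merge almost surely, so $G$ is connected. With Step 1 and Lemma 5.1 this gives (a).

*Step 3: the asymptotics of $\rho$.* We first claim that
$$q(r,n)\to\Phi(a)\qquad\text{whenever }r\to\infty\text{ and }\sigma^2n/r^2\to a\in(0,\infty).\tag{5.4}$$
The lower bound follows from Proposition 4.1. For the upper bound, use (5.3) with $a'<a$ in place of $a$. The remaining time is of order $r^2$, so Step 2 gives $\limsup q(r,n)\le\Phi(a')+C\eta/\sqrt{a-a'}$. Let $\eta\to0$ and then $a'\to a$.

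Take $r=\lfloor\epsilon\sigma\sqrt n\rfloor$. By (5.1) and (5.4),
$$\liminf_n\sigma\sqrt n\,\rho(n)\ge\Phi(\epsilon^{-2})/\epsilon.$$
Now use (5.2) with $m=\lceil\delta n\rceil$. Since $q(2r,n)\le C\epsilon$ by (c), we get
$$\limsup_n\sigma\sqrt n\,\rho((1+2\delta)n)\le\Phi(\epsilon^{-2})/\epsilon+C\epsilon/\sqrt\delta.$$
Letting $\epsilon\to0$ and then $\delta\to0$ gives $\sigma\sqrt t\,\rho(t)\to1/\sqrt\pi$.

*Step 4: the area of basins.* By mass transport, for every $s\le0$ the set $\{y:\pi^{y,s}(0)\in[0,1)\}$ has expected length $1$. Apply Markov's inequality to the basins that do not reach height $-t$. This gives $\nu(a)\le\rho(t)+t/a$, and the choice $t=a^{2/3}$ proves the upper bound.

For the lower bound, let $r=\lfloor\sigma\sqrt n\rfloor$ and $\pi_i=\pi^{ir,-2n}$ for $i=0,1,2$. Consider the event
$$H=\{\pi_1-\pi_0>r/2\text{ on }[-2n,-n]\}\cap\{\pi_0(0)=\pi_1(0)<\pi_2(0)\}.$$
The corresponding event for coalescing Brownian motions has some probability $c>0$. Replace the equality in $H$ by $\pi_1(0)-\pi_0(0)<\eta r$. By Proposition 4.1, the probability of the resulting open event has lower limit at least $c$. By (5.4) and Proposition 4.1,
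$$\lim_{\eta\to0}\limsup_n\mathbb P\big(0<\pi_1(0)-\pi_0(0)<\eta r\big)=0.$$
Hence $\liminf\mathbb P(H)\ge c$.

On $H$, the basin of $\pi_1(0)$ has area greater than $rn/2$. Translates of $H$ by distinct multiples of $r$ produce distinct basins. So $\nu(rn/2)\ge\mathbb P(H)/r$, and the lower bound follows from the monotonicity of $\nu$. ∎

## 6 Convergence to the Brownian web

**Theorem 6.1.** *If $\sigma>0$, then $\bar{\mathcal X}_n(v,\sigma)$ converges in distribution to the Brownian web.*

*Proof.* Bounded sets meet finitely many edges, and no edge is horizontal. So the paths are equicontinuous in the compactified plane, and $\bar{\mathcal X}_n(v,\sigma)\in\mathcal H$. The paths do not cross. We verify the conditions of Theorem 1.7.

*Condition $(I_1)$.* Given $\mathbf y$, choose lattice points $\mathbf z^n$ whose images under (1.1) converge to $\mathbf y$. The path $\pi^{\mathbf z^n}$ starts on a unique half-open edge $[\mathbf u^n,h(\mathbf u^n))$. By (A1), the law of this edge as seen from $\mathbf z^n$ does not depend on $n$. So after scaling, the distance between $\pi^{\mathbf z^n}$ and the path from the vertex $\mathbf u^n$ tends to zero in probability. Proposition 4.1 now gives $(I_1)$.

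*Condition $(E)$.* In the original coordinates, $\hat\eta_n$ counts points in an interval of length $(b-a)\sigma\sqrt n$. These points belong to a set of density at most $\rho(nt-3)$. By Theorem 5.3,
$$\mathbb E\hat\eta_n\le\big((b-a)\sigma\sqrt n+2\big)\rho(nt-3)\longrightarrow\frac{b-a}{\sqrt{\pi t}}.\qquad∎$$

## 7 The pinned phase and the proof of Theorem 1.5

If $\sigma>0$, Theorems 5.3 and 6.1 give alternative (I). Assume now that $\sigma=0$. We prove (II).

Proposition 3.2(ii) gives the bound on the fluctuations. By Chebyshev's inequality there is then an $r$ with $q(r,n)\ge1/2$ for all $n$. So $\rho_\infty\ge1/(2r)$ by (5.1). By Lemma 5.1 and ergodicity, there are infinitely many disjoint bi-infinite paths. It remains to prove the following.

**Proposition 7.1.** *If $\sigma=0$, then $\rho_\infty$ is an integer.*

*Proof.* Write $(\tau_{\mathbf z}\omega)_{\mathbf w}=\omega_{\mathbf z+\mathbf w}$ and $\tau=\tau_{(1,0)}$. Since $v$ may be irrational, we adjoin an independent uniform variable $u\in[0,1)$ and put $x_n=\lfloor u+nv\rfloor$. The map
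$$T(\omega,u)=(\tau_{(x_1,1)}\omega,\ u+v-x_1)$$
preserves the measure and commutes with $\tau$, which acts on $\omega$ only.

*Every $T$-invariant function depends on $u$ alone.* Let $f=f_1(\omega)f_2(u)$ and $f'=f_1'(\omega)f_2'(u)$ be bounded, where $f_1$ and $f_1'$ depend on finitely many cells and $\mathbb Ef_1=0$. Condition on $u$ and use (A3). This gives $\mathbb E[(f\circ T^n)f']\to0$. By density, $f\circ T^n\to0$ weakly for every $f\in L^2$ with $\mathbb E(f\mid u)=0$. If $f$ is bounded and invariant, then $f-\mathbb E(f\mid u)$ is also invariant, and so it vanishes. The general case follows by truncation.

*The current is a coboundary.* Summing over the bi-infinite paths $\gamma$, define
$$J_n=\sum_\gamma\big(\mathbf 1\{\gamma(n)\ge x_n\}-\mathbf 1\{\gamma(0)\ge0\}\big).$$
This is an integer-valued function of $(\omega,u)$, and $J_{n+1}=J_1+J_n\circ T$.

The paths that contribute to $J_n$ occupy, at time $n$, distinct points between $x_n$ and $\pi^{0,0}(n)$. Hence
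$$|J_n|\le(2|D_n-x_n|+1)M_n,\qquad M_n=\sup_{k\ge0}\frac1{2k+1}\sum_{|x-x_n|\le k}N_{(x,n)}.$$
By the maximal ergodic theorem, $\|M_n\|_6$ is finite, and it does not depend on $n$. Proposition 3.2(ii) and Hölder's inequality then give $\sup_n\|J_n\|_{3/2}<\infty$.

The averages $f_k=k^{-1}\sum_{n=1}^kJ_n$ satisfy
$$f_k-f_k\circ T=J_1+(J_1-J_{k+1})/k.$$
They have a weak subsequential limit $f$ in $L^{3/2}$, and $f-f\circ T=J_1$. Since $J_1$ is an integer, $e^{2\pi if}$ is $T$-invariant, and hence a function of $u$. Therefore $f-f\circ\tau$ is integer-valued.

*Conclusion.* Let $K$ be the number of bi-infinite paths through the cell $(0,0)$. The definition of $J_1$ gives
$$J_1-J_1\circ\tau=K\circ T-K.$$
So the integer-valued function $K+f-f\circ\tau$ is $T$-invariant. It thus equals its conditional expectation given $u$, which is $\mathbb EK=\rho_\infty$. ∎

This completes the proof of Theorem 1.5.

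## 8 Proofs of Theorems 1.3 and 1.4

### 8.1 Verification of the assumptions for translation invariant networks

Fix a rapidly mixing family $(\mathcal G_{\mathbf z})$. Call a random field $(\zeta_{\mathbf z})$ *quasi-local* if, for all $\mathbf z$ and $r$, the variable $\zeta_{\mathbf z}$ agrees outside an event of probability $\operatorname{neg}(r)$ with a variable measurable with respect to $\bigvee_{|\mathbf w-\mathbf z|\le r}\mathcal G_{\mathbf w}$.

**Lemma 8.1.** *(i) A quasi-local field generates a rapidly mixing family.*

*(ii) Suppose also that $\zeta_{\mathbf z}\in\{0,1\}$ and $\mathbb P(\zeta_{\mathbf z}=1)\ge c>0$. Then $\zeta$ vanishes on $r$ given consecutive sites of a row with probability at most $\operatorname{neg}(r)$.*

*Proof.* (i) Given $A$ and $B$, replace each $\zeta_{\mathbf a}$ by its approximation of radius $\operatorname{dist}(\mathbf a,B)/3$, and each $\zeta_{\mathbf b}$ by its approximation of radius $\operatorname{dist}(\mathbf b,A)/3$. The probability that some variable changes is bounded by an expression of the form on the right of (1.2). For each pair $(\mathbf a,\mathbf b)$, the two boxes used contain at most $(|\mathbf a-\mathbf b|+1)^2$ sites each and are at distance at least $|\mathbf a-\mathbf b|/3$. Now apply (1.2) for $(\mathcal G_{\mathbf z})$.

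(ii) Choose $k=\lfloor\sqrt r\rfloor$ of the sites at spacing $k$. Applying (i) to one site at a time gives the bound $(1-c)^k+k^2\operatorname{neg}(k)$. ∎

Fix $L\in\mathbb N$. We say that there is a *barrier* at $\mathbf z\in\mathbb Z^2$ if $|G|$ contains a straight segment from $\mathbf z+[-L,L)\times\{0\}$ to $\mathbf z+[-L,L)\times\{1\}$.

**Lemma 8.2.** *Assume (A1), and that the number of edges meeting $[0,1]^2$ has moments of all orders. Suppose that, for some $L$, barriers have positive probability and their indicators are quasi-local. Then (A2) holds.*

*Proof.* By Lemma 8.1(ii), outside an event of probability $\operatorname{neg}(r)$ there are barriers at some $(j_-,0)$ and $(j_+,0)$ with $-r\le j_-\le-L$ and $L+1\le j_+\le r$. Every path $\pi^{y,0}$ with $y\in[0,1)$ then starts between them and cannot cross them. By local finiteness it reaches height $1$, and it does so inside $[-r-L,r+L]$. Together with (A1), this proves (A2). ∎

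**Proof of Theorem 1.3.** Let $a$ be a power of $2$. The dilated network $aG$ satisfies the same hypotheses, because $(\mathcal G_{\lfloor\mathbf z/a\rfloor})$ is rapidly mixing whenever $(\mathcal G_{\mathbf z})$ is. If $aG$ belongs to the Scheidegger class with parameters $(v,\sigma\sqrt a)$, then $G$ does with parameters $(v,\sigma)$.

Dilation divides $\rho(0)$ by $a$. Also, by translation invariance, for large $a$ some edge of $G$ crosses the strip $\mathbb R\times[0,1/a]$ with positive probability. We may therefore assume that
$$\rho(0)<1\quad\text{and, for some }L,\text{ barriers have positive probability.}\tag{8.1}$$

A barrier is determined by $|G|$ in a bounded box, so Lemma 8.2 gives (A2). On the event $\{R_{\mathbf z}\le r-2\}$, the code $\omega_{\mathbf z}$ can be read from $|G|\cap(\mathbf z+[-r,r]^2)$. So the code is quasi-local, and Lemma 8.1(i) gives (A3). Since $\rho(0)<1$, Theorem 1.5 completes the proof. ∎

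**Remark 8.3.** Let $V\subset\mathbb Z^2$ be invariant under $\mathbb Z^2$, with rapidly mixing indicators and density in $(0,1)$. Howard's rule joins each point to the nearest point of $V$ in the next row, and breaks ties by independent coins. Lemma 8.1(ii) bounds the gaps in each row. This gives (A2) and the quasi-locality of the code. Since $\rho(0)=\mathbb P(\mathbf 0\in V)<1$, the network belongs to the Scheidegger class. The vertex set of [RSS23] is quasi-local with respect to an i.i.d. field, so it is included.

### 8.2 Verification of the assumptions for directed spanning forests

Let $V$ be a non-empty simple point process that is invariant under $\mathbb Z^2$. Consider the following conditions.

- **(B1)** The correlation function of each order exists and is bounded.
- **(B2)** There are a rapidly mixing family $(\mathcal G_{\mathbf z})$ and a constant $C$ with the following property. For $\mathbf z\in\mathbb Z^2$ and $r\in\mathbb N$, divide $\mathbf z+[-r,r)^2$ into half-open squares of side $2^{-r}$. The vector of the numbers of points of $V$ in these squares agrees, outside an event of probability $\operatorname{neg}(r)$, with a vector measurable with respect to $\bigvee_{|\mathbf w-\mathbf z|\le Cr}\mathcal G_{\mathbf w}$.

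**Proposition 8.4.** *Under (B1) and (B2), the DSF is a drainage network, and the number of its edges meeting $[0,1]^2$ has moments of all orders. If barriers have positive probability for some $L$, then (A1)–(A3) hold.*

*Proof. Edge lengths.* By (B2) and Lemma 8.1(ii), a lattice square of side $k$ is empty with probability at most $\operatorname{neg}(k)$. For each $\mathbf z\in\mathbb Z^2$, apply this to the square of side $\lceil\sqrt{r+|\mathbf z|}\rceil$ with lower left corner $\mathbf z$. Outside an event of probability $\operatorname{neg}(r)$, we get
$$|h(\mathbf u)-\mathbf u|\le C\sqrt{r+|\mathbf u|}\qquad\text{for all }\mathbf u\in V.\tag{8.2}$$
By (B1), almost surely there are no ties in heights or distances, and no three points are collinear.

Let $G_r$ consist of the edges starting in $[-r,r)^2$. For large $r$, on the event (8.2), $G_r$ contains every edge that meets $(-r/2,r/2)^2$. It can also be computed from the finite set $V_r=V\cap[-2r,2r)^2$. By (B1), $\mathbb P(\#V_r>r^3)\le\operatorname{neg}(r)$. This proves the moment bound.

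*Planarity.* A vertex cannot lie in the interior of $[\mathbf u,h(\mathbf u)]$, since it would be a nearer point above $\mathbf u$. Suppose that the edges from $\mathbf u\ne\mathbf w$ met at an interior point. Then $h(\mathbf u)\ne h(\mathbf w)$, and both these points are higher than $\mathbf u$ and $\mathbf w$. The triangle inequality gives
$$\|\mathbf u-h(\mathbf w)\|+\|\mathbf w-h(\mathbf u)\|\le\|\mathbf u-h(\mathbf u)\|+\|\mathbf w-h(\mathbf w)\|,$$
which contradicts the uniqueness of nearest points. The argument also applies to finite sets without ties.

*Stability under rounding.* Let $\delta=2^{-2r}$. Call $V_r$ *robust* if the following hold however its points are moved within their grid squares of side $\delta$:

- no two points have the same height, and no point has integer height;
- no point is equidistant from two others;
- no segment joining two points contains a point of $\mathbb Z^2$.

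The points, pairs and triples that violate these conditions form sets of Lebesgue measure $O(r^C\sqrt\delta)$. For the last condition, note that either the first point is within $\sqrt\delta$ of the lattice point, or the second lies in a cone of angle $O(\sqrt\delta)$ at the first. By (B1), $V_r$ is robust outside an event of probability $\operatorname{neg}(r)$.

Suppose that $V_r$ is robust and that (8.2) holds. Move each point linearly to the centre of its square. During the motion $G_r$ is unchanged as an abstract graph, and it remains planar. Its crossings of the integer heights move continuously. They never appear, disappear, collide or change cell. So their cells, ranks and successors are functions of the vector in (B2), taken with parameter $2r$.

Since no three points are collinear, a barrier lies in a single edge. It follows that the barrier indicators are quasi-local, and Lemma 8.2 gives (A2). The same vector determines $\omega_{\mathbf 0}$ when $R_{\mathbf 0}\le r/4$. So the code is quasi-local, and Lemma 8.1(i) gives (A3). ∎

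**Proof of Theorem 1.4.** Suppose first that $V$ is invariant under all translations and satisfies (B1) and (B2). These conditions are preserved by dilation by a power of $2$, and the DSF commutes with dilations. So we may assume (8.1). Proposition 8.4 and Theorem 1.5 then show that the DSF belongs to the Scheidegger class.

(i) Here (B1) is assumed and (B2) is immediate. It remains to check that the Ginibre ensemble is an example. It is a translation invariant determinantal process whose kernel satisfies $|K(\mathbf x,\mathbf y)|^2=\pi^{-2}e^{-\|\mathbf x-\mathbf y\|_2^2}$ [HKPV09]. Its correlation functions are bounded by Hadamard's inequality.

Determinantal processes are negatively associated. So for events $E$ and $F$ determined by the points in disjoint bounded sets $A$ and $B$, the covariance inequality of [PDL19, Theorem 2.5] gives
$$|\mathbb P(E\cap F)-\mathbb P(E)\mathbb P(F)|\le\big|\operatorname{Cov}(\#(V\cap A),\#(V\cap B))\big|=\int_A\int_B|K|^2.$$
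Hence the process is rapidly mixing.

(ii) The zero set is translation invariant [HKPV09], and its correlation functions of each order are bounded [NS12]. Condition (B2) is proved in the Appendix.

(iii) The $k$-point function is at most $(\sup_{\mathbf x}\sum_{\mathbf z}p(\mathbf x-\mathbf z))^k$, so (B1) holds. Condition (B2) holds with $\mathcal G_{\mathbf z}=\sigma(\Lambda_{\mathbf z})$, by a union bound over the distant lattice sites.

With positive probability a given large box contains exactly two points, one near $(0,-\frac12)$ and one near $(0,\frac32)$. The edge between them provides a barrier. So (A1)–(A3) hold. We exclude the pinned phase by a local modification of the kind used in [CT13] and described in [G26].

Suppose that there are two bi-infinite paths. Let $\mathbf u$ and $\mathbf u'$ be their first vertices of positive height, with $\mathbf u(2)<\mathbf u'(2)$. Let $B$ be the closed ball with centre $\mathbf u$ and radius $\|\mathbf u'-\mathbf u\|$. Let $I$ be the finite set of sites $\mathbf z$ such that $\mathbf z+\Lambda_{\mathbf z}$ lies in $B\setminus\{\mathbf u'\}$ and is higher than $\mathbf u$.

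By (8.2), for large $k$ the square $U_k=[0,1]\times[k,k+1]$ misses $B$, and it also misses every ball with centre $\mathbf w\in V$, $\mathbf w(2)\le0$, and radius $\|h(\mathbf w)-\mathbf w\|$. Move the points indexed by $I$ to arbitrary positions in $U_k$. The two paths up to $\mathbf u$ and $\mathbf u'$ are unchanged, and now $h(\mathbf u)=\mathbf u'$.

There are countably many pairs $(I,k)$, so one deterministic pair works with positive probability. Since $p>0$ everywhere, Fubini's theorem shows that two distinct bi-infinite paths merge with positive probability. This contradicts Lemma 5.1(ii). So alternative (I) of Theorem 1.5 holds. ∎

## 9 Appendix

**Proof of (B2) for the zeros of the Gaussian entire function.** This is a version of the almost independence principle for Gaussian zeros (see [NSV07]). Here $|\cdot|$ denotes the modulus on $\mathbb C$.

Let $W$ be a standard complex white noise, and let $\mathcal G_{\mathbf z}$ be generated by $W$ on $\mathbf z+[0,1)^2$. These $\sigma$-fields are independent. The entire function
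$$F(z)=\pi^{-1/2}\int_{\mathbb C}e^{z\bar w-|w|^2/2}\,W(dw)$$
has covariance $e^{z\overline{z'}}$, so it is the Gaussian entire function. Fix a lattice point $z_0$. Let $F_r$ be the entire function obtained by integrating only over $|w-z_0|\le3r$, and let $\mathbb D$ be the disc $|z-z_0|\le2r$.

For $z\in\mathbb D$, the complex Gaussian variables $F_r(z)$ and $F(z)-F_r(z)$ are independent, and
$$\frac{\mathbb E|F(z)-F_r(z)|^2}{\mathbb E|F(z)|^2}=\frac1\pi\int_{|w-z_0|>3r}e^{-|z-w|^2}\,dw\le e^{-r^2}.$$
The reciprocal of a complex Gaussian variable is integrable. Hence
$$\mathbb E\log^+|F/F_r|(z)\le\mathbb E|F(z)-F_r(z)|\;\mathbb E|F_r(z)|^{-1}\le Ce^{-r^2/2}.$$
Moreover $\mathbb E\log|F/F_r|(z)\ge0$, because $F(z)$ has the larger variance. So the same bound holds for the negative part of the logarithm. By Markov's inequality, outside an event of probability $\operatorname{neg}(r)$,
$$\int_{\mathbb D}\big|\log|F/F_r|\big|\le e^{-r^2/4}.\tag{9.1}$$

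Let $\delta=2^{-r}$. The zeros of $F$ have constant intensity. So, except with probability $O(r^2\delta)$, no zero of $F$ in $\mathbb D$ lies within $\delta^2$ of a grid line.

For each grid square $Q$ in $z_0+[-r,r)^2$, choose smooth functions $\phi^-\le\mathbf 1_Q\le\phi^+$ that equal $\mathbf 1_Q$ outside the $\delta^2$-neighbourhood of $\partial Q$ and satisfy $\|\Delta\phi^\pm\|_\infty\le C\delta^{-4}$. The counting measure of the zeros of $F$ is $n_F=\frac1{2\pi}\Delta\log|F|$, and similarly for $F_r$. So for large $r$, (9.1) gives
$$|n_F(\phi^\pm)-n_{F_r}(\phi^\pm)|\le C\delta^{-4}e^{-r^2/4}<1.$$
Since $n_F(\phi^\pm)=n_F(Q)$, we get $|n_{F_r}(Q)-n_F(Q)|<1$. The two counts are therefore equal for every $Q$. As $F_r$ depends only on the noise within distance $3r$ of $z_0$, this proves (B2). ∎

## References

[A79] R. Arratia. Coalescing Brownian motions on the line. Ph.D. thesis, University of Wisconsin, Madison, 1979.

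[AGL01] M. Aizenman, S. Goldstein and J. L. Lebowitz. Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. *J. Stat. Phys.* 103, 2001.

[BB07] F. Baccelli and C. Bordenave. The radial spanning tree of a Poisson point process. *Ann. Appl. Probab.* 17, 2007.

[BHT20] O. Blondel, M. R. Hilário and A. Teixeira. Random walks on dynamical random environments with nonuniform mixing. *Ann. Probab.* 48, 2020.

[BSS19] R. Basu, S. Sarkar and A. Sly. Coalescence of geodesics in exactly solvable models of last passage percolation. *J. Math. Phys.* 60, 2019.

[CFD09] C. F. Coletti, L. R. G. Fontes and E. S. Dias. Scaling limit for a drainage network model. *J. Appl. Probab.* 46, 2009.

[CK19] J. Chaika and A. Krishnan. Stationary coalescing walks on the lattice. *Probab. Theory Related Fields* 175, 2019.

[CLPZ26] G. Chen, X. Li, E. B. Procaccia and Y. Zong. A Brownian web invariance principle: localized disturbance flows and Hastings–Levitov(0). arXiv:2611.22175, 2026.

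[CSST21] D. Coupier, K. Saha, A. Sarkar and V. C. Tran. The 2d-directed spanning forest converges to the Brownian web. *Ann. Probab.* 49, 2021.

[CT13] D. Coupier and V. C. Tran. The 2d-directed spanning forest is almost surely a tree. *Random Structures Algorithms* 42, 2013.

[FFW05] P. A. Ferrari, L. R. G. Fontes and X.-Y. Wu. Two-dimensional Poisson trees converge to the Brownian web. *Ann. Inst. H. Poincaré Probab. Statist.* 41, 2005.

[FINR04] L. R. G. Fontes, M. Isopi, C. M. Newman and K. Ravishankar. The Brownian web: characterization and convergence. *Ann. Probab.* 32, 2004.

[G25] T. Garcia-Sanchez. The directed spanning forest: coalescence versus dimension. arXiv:2507.13289, 2025.

[G26] T. Garcia-Sanchez. Connected components and topological ends of stationary planar forests. arXiv:2604.04672, 2026.

[GP17] S. Ghosh and Y. Peres. Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. *Duke Math. J.* 166, 2017.

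[GS20] S. Ghosh and K. Saha. Transmission and navigation on disordered lattice networks, directed spanning forests and Brownian web. *J. Stat. Phys.*, 2020. arXiv:2002.06898.

[HKPV09] J. B. Hough, M. Krishnapur, Y. Peres and B. Virág. *Zeros of Gaussian Analytic Functions and Determinantal Point Processes.* AMS, 2009.

[NRS05] C. M. Newman, K. Ravishankar and R. Sun. Convergence of coalescing nonsimple random walks to the Brownian web. *Electron. J. Probab.* 10, 2005.

[NS12] F. Nazarov and M. Sodin. Correlation functions for random complex zeroes: strong clustering and local universality. *Comm. Math. Phys.* 310, 2012.

[NSV07] F. Nazarov, M. Sodin and A. Volberg. Transportation to random zeroes by the gradient flow. *Geom. Funct. Anal.* 17, 2007.

[NT15] J. Norris and A. Turner. Weak convergence of the localized disturbance flow to the coalescing Brownian flow. *Ann. Probab.* 43, 2015.

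[PDL19] A. Poinas, B. Delyon and F. Lavancier. Mixing properties and central limit theorem for associated point processes. *Bernoulli* 25, 2019. arXiv:1705.02276.

[RR97] I. Rodriguez-Iturbe and A. Rinaldo. *Fractal River Basins: Chance and Self-Organization.* Cambridge University Press, 1997.

[RSS16A] R. Roy, K. Saha and A. Sarkar. Random directed forest and the Brownian web. *Ann. Inst. H. Poincaré Probab. Statist.* 52, 2016.

[RSS16B] R. Roy, K. Saha and A. Sarkar. Hack's law in a drainage network model: a Brownian web approach. *Ann. Appl. Probab.* 26, 2016.

[RSS23] R. Roy, K. Saha and A. Sarkar. Scaling limit of a drainage network model on perturbed lattice. arXiv:2302.09489, 2023.

[S67] A. E. Scheidegger. A stochastic model for drainage patterns into an intramontane trench. *Bull. Ass. Sci. Hydrol.* 12, 1967.

[SS11] A. Sarkar and R. Sun. Brownian web and oriented percolation: density bounds. arXiv:1111.2449, 2011.

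[SSS17] E. Schertzer, R. Sun and J. M. Swart. The Brownian web, the Brownian net, and their universality. In *Advances in Disordered Systems, Random Processes and Some Applications*, Cambridge University Press, 2017.
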